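\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{rhp}{RH problem}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\c@l}{}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
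\newcommand{\cR}{\mathcal R}

\begin{document}
\title{Painlev\'e transcendents and the collisionless shock\\ in the Toda lattice and in nearby FPUT chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Toda lattice
\[
\dot a_n=a_n(b_{n+1}-b_n),\qquad \dot b_n=2(a_n^2-a_{n-1}^2),\qquad n\in\Z,
\]
with generic decaying data, for which the reflection coefficient has modulus one at the spectral edges. By $\bar\partial$-steepest descent and double scaling we find its long-time asymptotics on the whole neighborhood $\bigl||n|/t-1\bigr|\le\delta$ of the sound fronts. The solution passes from a Hastings--McLeod profile, through a linear ramp and a train of pulses, to a modulated cnoidal wave. The three formulas have explicit phases and error bounds, and no gap is left between them. They remain true for an open set of solutions of every Fermi--Pasta--Ulam--Tsingou (FPUT) chain whose potential agrees with the Toda potential to high order at the equilibrium.

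\medskip\noindent\textit{Keywords:} Toda lattice, FPUT chain, Riemann--Hilbert problem, $\bar\partial$-steepest descent, Painlev\'e II, collisionless shock.

\noindent\textit{Mathematics Subject Classification:} 37K40; 37K60; 35Q15; 34M55.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the behavior near $n=\pm t$ of the doubly infinite Toda lattice
\begin{align}
&\dot a_n=a_n(b_{n+1}-b_n),\qquad \dot b_n=2(a_n^2-a_{n-1}^2),\label{toda}\\
&a_n(0)>0,\qquad \sum_{n\in\Z}(1+|n|)^6\bigl(|a_n(0)-\tfrac12|+|b_n(0)|\bigr)<\infty.\label{data}
\end{align}
With $2a_n=e^{-(x_{n+1}-x_n)/2}$ and $b_n=-\dot x_n/2$, this is the FPUT chain with potential $e^{-x}+x-1$, whose speed of sound is one. It is completely integrable. Its solutions are global and keep the decay \eqref{data}; see \cite{Te}.

The long-time asymptotics were derived by Novokshenov and Habibullin \cite{NH}. Kamvissis \cite{Ka} proved them in the absence of solitons by the method of Deift and Zhou \cite{DZ1}. Kr\"uger and Teschl \cite{KT} treated all data \eqref{data} when $|n|/t$ stays away from $1$. At the fronts, Kamvissis obtained Painlev\'e II asymptotics for soliton-free data whose reflection coefficient satisfies $|R(\pm1)|<1$. Such data are exceptional, since $R(\pm1)=-1$ on an open dense set \cite{BT}. Kr\"uger and Teschl pointed out that a collisionless shock should then appear, and left this region open. Bilman and Trogdon \cite{BT} built a $g$-function for it in order to compute solutions numerically. They list both the shock region and the transition to the Painlev\'e region as places where the asymptotics are unknown.

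For the Korteweg--de Vries equation the collisionless shock was discovered by Ablowitz and Segur \cite{AS} and analyzed by Deift, Venakides and Zhou \cite{DVZ}; see also \cite{AM}. Shock regions have since been found for the modified Camassa--Holm equation \cite{XYZ} and for step-like solutions of the nonlinear Schr\"odinger (NLS) equation \cite{FWZ}. Related transitions occur for Painlev\'e II itself \cite{Bo} and for gap probabilities \cite{FK}. Much less is known without integrability. Deift and Zhou \cite{DZ3} treated perturbations of the defocusing NLS equation by following the scattering data in time, and Bilman and Nenciu \cite{BN} studied this evolution numerically for perturbed Toda lattices. The decay theorem of Mielke and Patz \cite{MP} for FPUT chains needs a nonlinearity of degree greater than four, whereas that of the Toda lattice is quadratic.

The question we answer is this: what does a generic solution look like when $n/t\to\pm1$ at an arbitrary rate? The symmetry
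\begin{equation}\label{refl}
(a_n,b_n)\mapsto(a_{-n-1},-b_{-n})
\end{equation}
reduces it to the right front. Put
\[
s=2(n-t)t^{-1/3},\qquad \tau=4t(1-n/t)^{3/2}\quad(n<t).
\]
For a small $\delta>0$ and a large integer $L$ we distinguish three regions.
\begin{center}
\begin{tabular}{cll}
\hline
Region & Definition & Behavior\\ \hline
I & $s\ge-L$,\quad $n\le(1+\delta)t$ & Painlev\'e II transcendent\\
II & $1\le\tau\le\log t+L\log\log t$ & ramp and train of pulses\\
III & $\tau\ge\log t+L\log\log t$,\quad $n\ge(1-\delta)t$ & modulated cnoidal wave\\ \hline
\end{tabular}
\end{center}
Theorem \ref{main} gives $a_n$ and $b_n$ in all three, under \eqref{data} and with any number of solitons. Together with \cite{KT} it describes generic solutions on the whole lattice. Theorem \ref{pert} extends the result to chains that need not be integrable.

Our starting point is the work of Wang, Xu and Fan \cite{WXF} on the defocusing mKdV equation with non-zero boundary conditions. There too, saddle points merge at a spectral edge where $|R|=1$, and the phase is not a polynomial. They replace the phase by a cubic under a double scaling and match with the Painlev\'e II model. Following Cuccagna and Jenkins \cite{CJ}, they cancel the singularity of $(1-|R|^2)^{-1}$ against a scalar factor inside a $\bar\partial$-extension \cite{MM}. We use both ideas. Three further difficulties arise, the first two because $s$ is unbounded.

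First, in region II a band is born at the spectral edge. We describe it by orthogonal polynomials, as is done for the birth of a cut in \cite{BL,CG}. Second, the elliptic curve of \cite{DVZ,BT} degenerates at both ends of region III, and at one end the outer parametrix is too large for the usual small-norm argument. We estimate instead the quotient of its values at two points. This quotient is a Szeg\H o kernel, as in \cite{Ko}, and its growth is exactly offset by the decay of the Cauchy operator between scales. Third, for perturbed chains the Jost functions must be controlled although $1-|R|^2$ vanishes. We get polynomial bounds from Parseval's identity and Bernstein's inequality.

Section \ref{s2} recalls the scattering theory. Section \ref{s3} sets up the Riemann--Hilbert (RH) problem and removes its poles and its singularity. Section \ref{s4} carries out the asymptotic analysis and ends with the main theorem. Section \ref{s5} treats perturbed chains. The model problems are collected in the appendix.

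\begin{remark}
For the exceptional data with $|R(-1)|<1$ we treat region I only. In Section \ref{s5} the perturbing force must vanish to order $24$. This number is not optimized, and the method does not reach the original quadratic FPUT chain.
\end{remark}

\paragraph{Notations.}
\begin{itemize}
\item $f\lesssim g$ means $f\le Cg$, and $f\asymp g$ means $f\lesssim g\lesssim f$. Constants $c,C>0$ may depend on the data and, in regions I and II, on $L$. We write $\langle k\rangle=(1+|k|^2)^{1/2}$.
\item $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices, and $\mathsf J=i\sigma_2=\sm01{-1}0$.
\item A row vector is \emph{symmetric} if $v(-k)=v(k)\sigma_1$. A matrix is symmetric if $N(-k)=\sigma_1N(k)\sigma_1$.
\item $F[N]=(N_{11}+N_{21})(N_{12}+N_{22})$, and $F_2[N]$ is the coefficient of $k^{-2}$ in $F[N]$ at $k=\infty$.
\item The second argument of a Jacobi elliptic function is its modulus.
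\end{itemize}

\section{Forward Scattering Transform}\label{s2}

The facts in this section can be found in \cite[Chapters 10 and 13]{Te} and \cite[Section 3]{KT}.

\subsection{Jost functions}

The Lax operator is $(Hf)(n)=a_nf(n+1)+a_{n-1}f(n-1)+b_nf(n)$. For $0<|z|\le1$ put
\[
\lambda=\tfrac12(z+z^{-1}),\qquad w=\tfrac12(z-z^{-1}).
\]
The Jost functions solve $H\psi_\pm=\lambda\psi_\pm$ with $z^{\mp n}\psi_\pm(z,n)\to1$ as $n\to\pm\infty$. The standard bound on the transformation operator gives the following.

\begin{lemma}\label{jost}
Suppose that $\sum_{n\ge n_0}(1+n-n_0)^{p+1}(|a_n-\frac12|+|b_n|)\le C_0$ and $a_n\ge1/C_0$. Then for $n\ge n_0$ the function $z^{-n}\psi_+(z,n)$ is analytic in $|z|<1$, and its $C^p$ norm on $|z|\le1$ is bounded in terms of $C_0$ and $p$. The same holds for $\psi_-$ on a left half-line.
\end{lemma}

\subsection{Scattering data}

Let $\mathcal W(f,g)=a_n(f(n)g(n+1)-f(n+1)g(n))$. Put $A=\mathcal W(\psi_-,\psi_+)$ and, on $|z|=1$, $B=\mathcal W(\psi_-,\overline{\psi_+})$. The transmission and reflection coefficients are
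\[
T=w/A,\qquad R=-B/A,\qquad\text{and we write}\quad \rho=1-|R|^2=|w/A|^2.
\]
They satisfy $T\psi_-=\overline{\psi_+}+R\psi_+$ and $R(\bar z)=\overline{R(z)}$.

The function $zA(z)$ is analytic in the disc. Its zeros there are finitely many simple points $z_j\in(-1,1)\setminus\{0\}$, which correspond to the eigenvalues of $H$. Under \eqref{data}, $A$ and $B$ are $C^5$ on the circle. Since $|A|^2=|B|^2+|w|^2$, the only possible zeros of $A$ on the circle are simple zeros at $\pm1$, shared by $B$. Hence $R\in C^4$.

We call the edge $z=-1$ \emph{generic} if $A(-1)\ne0$. Then $R(-1)=-1$, and we put
\[
\gamma=4/A(-1)^2>0.
\]
Otherwise $-1<R(-1)<1$. In regions II and III the edge is always assumed generic.

\subsection{Time evolution of the scattering data}

Under \eqref{toda},
\begin{equation}\label{evol}
A(z,t)=A(z,0),\qquad B(z,t)=e^{2tw}B(z,0),
\end{equation}
and the norming constant of $z_j$ is multiplied by $e^{2tw(z_j)}$. From now on $R$ is the reflection coefficient at $t=0$.

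\section{Inverse Scattering and the RH Problem}\label{s3}

\subsection{A basic RH problem}

We map the disc to the upper half-plane $\C^+$ by
\[
z=\frac{k-i}{k+i}=-e^{i\xi},\qquad \xi=2\arctan k,\qquad \lambda=\frac{k^2-1}{k^2+1},\qquad w=\frac{-2ik}{1+k^2}.
\]
The edge $z=-1$ becomes $k=0$, and $\lambda=\infty$ becomes $k=\pm i$. At a generic edge,
\[
\rho(k)=\gamma k^2\vartheta(k),\qquad \vartheta\in C^4\ \text{even},\qquad \vartheta(0)=1.
\]
Let $m$ be the symmetric row vector which equals $(T\psi_-(z,n)z^n,\ \psi_+(z,n)z^{-n})$ in $\C^+$. By \cite[Section 3]{KT} it solves the following problem.

\begin{rhp}\label{basic}
The symmetric vector $m$ is meromorphic off $\R$ and continuous up to $\R\cup\{\infty\}$ from each side.
\begin{itemize}
\item Jump condition: on $\R$,
\[
m_+=m_-\mat{\rho}{-\overline Re^{-2i\theta}}{Re^{2i\theta}}1,\qquad \theta=n\xi-t\sin\xi .
\]
\item Residue conditions: in $\C^+$ only $m_1$ has poles. They are simple, and $\operatorname{Res}_{z=z_j}m_1=c_j(e^{2i\theta}m_2)|_{z=z_j}$ with constants $c_j\neq0$.
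\end{itemize}
\end{rhp}

Let $\widehat m$ be defined like $m$, with $\psi_\pm(n)$ replaced by $a_n\psi_\pm(n+1)-a_{n-1}\psi_\pm(n-1)$. It satisfies the same conditions, apart from additional simple poles at $k=\pm i$. The kernel of $(H-\lambda)^{-1}$ is $\psi_-(n)\psi_+(n')/A$ for $n\le n'$. Expanding it at $\lambda=\infty$ gives
\begin{align}
m_1m_2&=1+b_n\lambda^{-1}+\bigl(a_n^2+a_{n-1}^2+b_n^2-\tfrac12\bigr)\lambda^{-2}+O(\lambda^{-3}),\label{rec1}\\
m_1\widehat m_2+m_2\widehat m_1&=2(a_n^2-a_{n-1}^2)\lambda^{-1}+O(\lambda^{-2}),\qquad m_1\widehat m_2-m_2\widehat m_1=2w.\label{rec2}
\end{align}
Every transformation below is specified in $\C^+$, extended by symmetry, and applied to both $m$ and $\widehat m$.

\subsection{Saddle points and the signature table}

We have
\[
\theta'(k)=\frac{2(n+t)(k^2-k_0^2)}{(1+k^2)^2},\qquad k_0^2=\frac{t-n}{t+n},
\]
so the saddle points $\pm k_0$ merge at the edge when $n=t$. For $n<t$ and $0\le\alpha\le k_0$, define $\beta\ge k_0$ by
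\begin{equation}\label{beta}
\frac1{1+\alpha^2}+\frac1{1+\beta^2}=1+\frac nt .
\end{equation}
Then $\beta\asymp k_0$ and $t\beta^3\asymp\tau$. We call $\pm(\alpha,\beta)$ the \emph{gaps}. Let $y(k)=\sqrt{(k^2-\alpha^2)(k^2-\beta^2)}$ be cut along the gaps, with $y\sim k^2$ at infinity, and put
\[
g'(k)=\frac{4t\,y(k)}{\sqrt{(1+\alpha^2)(1+\beta^2)}\,(1+k^2)^2}.
\]
By \eqref{beta}, $g'-\theta'$ has no poles at $\pm i$. We fix $g$ by requiring that $g-\theta$, which is analytic off $[-\beta,\beta]$, vanish at infinity. Then $g$ is odd. The maximum principle, applied to $k^2(g'-\theta')$ on $|k|\ge2\beta$, gives $g-\theta=O(t\beta^4/|k|)$ there. Put
\begin{equation}\label{periods}
h(k)=\int_{\max(|k|,\alpha)}^\beta|g'|,\qquad h_0=\int_\alpha^\beta|g'|,\qquad \Omega=\int_{-\alpha}^\alpha|g'|.
\end{equation}
On $[-\beta,\beta]$ we have $g_-=\overline{g_+}$ and $\im g_+=-h$. On $\pm(\alpha,\beta)$ we have $\re g_+=\mp\Omega/2$.

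In region I we set $g=\theta$ and $\alpha=\beta=0$. In region II we take $\alpha=0$, so that $\beta^2=(t-n)/n$. In region III we take for $\alpha$ the largest solution in $(0,k_0)$ of
\begin{equation}\label{alpha}
\rho(\alpha)\,e^{2h_0}=1 .
\end{equation}

\begin{lemma}\label{sizes}
Let $\delta$ be small and $L$ large. For large $t$ in region III, equation \eqref{alpha} has a solution, and
\[
t\alpha^2\beta\gtrsim L,\qquad h_0\asymp t\beta(\beta-\alpha)^2\asymp\log(1/\beta),\qquad \beta/\alpha\lesssim h_0^{1/2}.
\]
\end{lemma}

\begin{proof}
Regard $h_0$ and $\beta$ as functions of $\alpha$. At $\alpha=k_0$ the left side of \eqref{alpha} is less than one. At $\alpha=0$ we have $h_0=\frac\tau3(1+O(\beta^2))$ and $\beta^2\asymp(\tau/t)^{2/3}$. Considering $\tau\le2\log t$ and $\tau>2\log t$ separately, we find
\[
2h_0(0)+\log\beta(0)^2\ge\tfrac12L\log\tau .
\]
For $\alpha\le\beta/2$ we have $\beta(0)^2-\beta^2=O(\alpha^2)$ and $0\le k-\sqrt{k^2-\alpha^2}\le\alpha^2/k$. Hence $h_0(0)-h_0(\alpha)\lesssim t\alpha^2\beta\log(\beta/\alpha)$. At the point where $t\alpha^2k_0=cL$ this gives
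\[
2h_0+\log\rho(\alpha)\ge\bigl(\tfrac12L-C(cL+1)\bigr)\log\tau>0,
\]
if $c$ is small. So a larger $\alpha$ solves \eqref{alpha}.

The relation $h_0\asymp t\beta(\beta-\alpha)^2$ follows from \eqref{periods}. If $\alpha\le\beta/2$, it gives $(\beta/\alpha)^2\lesssim t\beta^3\asymp h_0$. Finally, \eqref{alpha} reads $h_0=\log(1/\beta)+\log(\beta/\alpha)+O(1)$, whence $h_0\asymp\log(1/\beta)$.
\end{proof}

Fix a small $c_0>0$, and then take $\delta\ll c_0^2$. Join the end of the segment $\beta+e^{i\pi/6}[0,c_0]$ to the end of its mirror image in $i\R$ by the circular arc $\im\xi=\mathrm{const}$ that passes above $i$. The \emph{outer lens} $\cO\subset\C^+$ is the unbounded region between this curve and $\R\setminus[-\beta,\beta]$. For small $c_0$ it stays away from $i$ and from the poles. In region III the \emph{inner lens} $\cI$ is the triangle with vertices $\pm\alpha$ and $i\alpha/\sqrt3$.

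\begin{proposition}\label{sign}
On $\cO\cap\{|k|\ge3c_0\}$ we have $\im g\gtrsim t\im\xi$. On the rest of $\cO$,
\[
\im\theta\ge c\bigl(t|k|^2+(n-t)_+\bigr)\im k-C\ \ \text{in region I},\qquad \im g\gtrsim t|y|\im k\ \ \text{in regions II, III}.
\]
On $\cI$ we have $-\im g-h_0\gtrsim t|y|\im k$.
\end{proposition}

\begin{proof}
On the first set, $4c_0\le|\re\xi|\le\pi$ and $\im\xi\le2c_0$. Therefore
\[
\im\theta=n\im\xi-t\cos(\re\xi)\sinh(\im\xi)\gtrsim t\im\xi .
\]
Since $g-\theta$ is real for real $|k|>\beta$, its imaginary part on this set is $O(t\beta^4\im\xi)$.

On the rest of $\cO$ we have $|\arg y|\le\pi/3$, and $|\arg k^2|\le\pi/3$. So $\re g'\gtrsim t|y|$ in regions II and III, and $\re\theta'\ge c(t|k|^2+(n-t)_+)-Ct^{1/3}$ in region I. On $\cI$ we have $|\arg(-y)|\le\pi/6$, so $-\re g'\gtrsim t|y|$. Now integrate vertically from the real axis.
\end{proof}

\subsection{A regular RH problem}

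\textbf{Step 1: the poles.} We proceed as in \cite{KT}. If $z_j>0$, then $e^{2i\theta}=O(e^{-ct})$ at $z_j$. If $z_j=-e^{-x}$, then $|e^{2i\theta}|=e^{2t\sinh x-2nx}\ge e^{ct}$ there, for small $\delta$. Multiply $m$ by $\Pi^{\sigma_3}$, where $\Pi=\prod_{z_j<0}(z-z_j)/(1-z_jz)$. This moves the poles with $z_j<0$ to the second component, and all residue coefficients become $O(e^{-ct})$. A triangular factor in a small fixed disc around each pole replaces that pole by a jump $I+O(e^{-ct})$ on a circle. Call the result $m^{(1)}$. On $\R$ it has the jump of $m$ with $R$ replaced by
\[
r=R\,\Pi^2,\qquad |r|=|R|,\qquad r|_{k=0}=R(-1).
\]

\textbf{Step 2: the singularity at $k=0$.} In regions I and II put $S=S_1=1$. In region III let $\kappa=\alpha/\beta$ and $\kappa'=\sqrt{1-\kappa^2}$, and let $K,K'$ be the complete elliptic integrals of the first kind with these moduli. Define
\begin{align*}
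\log S(k)&=\frac{y(k)}{2\pi i}\left(\int_{-\alpha}^\alpha\frac{2\log(\alpha/|x|)\,dx}{|y(x)|(x-k)}+\omega\int_{\alpha<|x|<\beta}\frac{dx}{|y(x)|(x-k)}\right),\\
\log S_1(k)&=\frac1{2\pi i}\int_{-\alpha}^\alpha\frac{\log(\vartheta(x)/\vartheta(\alpha))}{x-k}\,dx .
\end{align*}
We choose $\omega$ so that the density in $\log S$ has total mass zero. The substitution $x=\alpha\sn(u,\kappa)$ and the classical formula $\int_0^K\log\sn u\,du=-\frac\pi4K'-\frac12K\log\kappa$ give
\begin{equation}\label{omega}
\omega=\frac K{K'}\log\frac\beta\alpha-\frac\pi2 .
\end{equation}

\begin{proposition}\label{scalar}
The functions $\log S$ and $\log S_1$ are odd and vanish at infinity. Moreover:
\begin{itemize}
\item $S_+/S_-=k^2/\alpha^2$ and $(SS_1)_+/(SS_1)_-=\rho(k)/\rho(\alpha)$ on $(-\alpha,\alpha)$;
\item $S_+S_-=e^{\pm i\omega}$ on $\pm(\alpha,\beta)$;
\item $|S(k)|\asymp|k|/(|k|+\alpha)$ and $S_1=1+O(\alpha^2)$ in $\C^+$.
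\end{itemize}
\end{proposition}

\begin{proof}
Both densities are even, and the jumps follow from the Plemelj formula. The density of $\log S_1$ vanishes at $\pm\alpha$ and has Lipschitz constant $O(\alpha)$, which gives the bound on $S_1$.

Since $\arg S_+$ is constant on each gap, $\log|S|$ extends harmonically from $\C^+$ across the gaps by even reflection. Subtract $\log|k/(k+\sqrt{k^2-\alpha^2})|$. The difference is a bounded harmonic function. It vanishes on $[-\alpha,\alpha]$ and lies in $[0,\log2]$ for real $|k|\ge\beta$. Hence it lies in $[0,\log 2]$ everywhere.
\end{proof}

\section{Long-time Analysis in the Transition Regions}\label{s4}

\subsection{A hybrid $\bar\partial$-RH problem}

Extend $r$ to $\cO$ as $\sum_{j\le3}(i\im\xi)^j\partial_\xi^jr(\re\xi)/j!$. Then $|\bar\partial r|\lesssim(\im\xi)^3\langle k\rangle^{-2}$. Extend $\bar r/\vartheta$ to $\cI$ in the same way, and divide by $\gamma k^2$ to get an extension of $\bar r/\rho$. Put
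\[
G=\mat10r1\ \text{in }\cO,\qquad G=\mat1{-\bar r/\rho}01\ \text{in }\cI,\qquad G=I\ \text{elsewhere in }\C^+,
\]
and define
\[
m^{(2)}=m^{(1)}e^{-i\theta\sigma_3}G^{-1}(S_1d)^{-\sigma_3},\qquad d=Se^{-ig}.
\]
Near $\pm i$, $m^{(2)}$ is $m$ times an analytic diagonal matrix of determinant one. In region III, $m_1$ and $\widehat m_1$ contain the factor $T=O(k)$, and $|S|\asymp|k|/\alpha$ near $0$. So $m^{(2)}$ and $\widehat m^{(2)}$ are bounded at $k=0$, in spite of the double pole of $G$.

The two triangular factorizations of the jump, together with \eqref{alpha} and Proposition \ref{scalar}, show that no jump remains on $\R$ outside the gaps. Thus $m^{(2)}$ satisfies the first two conditions of the following problem.

\begin{rhp}\label{hyb}
Find a $2\times2$ matrix $M$ with these properties.
\begin{itemize}
\item $M_+=M_-V$. On the gaps and on the lens boundaries, $V=(S_1d)_-^{\sigma_3}V_0(S_1d)_+^{-\sigma_3}$. Here $V_0=\sm\rho{-\bar r}r1$ on the gaps. On the lens boundaries in $\C^+$, oriented with the lens on the right, $V_0=G$. On the circles of Step 1, $V=I+O(e^{-ct})$. The jumps in $\C^-$ follow by symmetry.
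\item $\bar\partial M=MW$, where $W=-(S_1d)^{\sigma_3}\,\bar\partial G\,(S_1d)^{-\sigma_3}$.
\item $M(\infty)=I$.
\end{itemize}
\end{rhp}

On $\cI$ we have $|d^2/(\gamma k^2)|\asymp e^{2(\im g+h_0)}$. Since $|y|\ge(\im k)^2$, Proposition \ref{sign} gives
\begin{equation}\label{W}
|W|\lesssim|\im\xi|^3e^{-ct|\im\xi|^3}\langle k\rangle^{-2}\lesssim t^{-1}\langle k\rangle^{-2}.
\end{equation}
Jumps are understood in the $L^2$ sense. The quotient of two solutions has no jump and is annihilated by $\bar\partial$. By Liouville's theorem, a solution has determinant one, is unique, and is therefore symmetric.

\begin{lemma}\label{recon}
Let $0\le\ell\le k_*$ and $\cE\gtrsim\ell k_*^2$, with $k_*$ and $\cE$ small. Suppose that $M$ exists and that, in a fixed disc around $i$, it equals $N+O(\cE)$ up to a diagonal right factor of determinant one. Suppose that $N=I+N_1/k+N_2/k^2$ is symmetric and $|N_j|\lesssim\ell k_*^{j-1}$. Then
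\begin{equation}\label{ab}
b_n=2F_2[N]+O(\cE),\qquad 2a_n=1-2F_2[N]+O(\cE).
\end{equation}
\end{lemma}

\begin{proof}
Put $X=(1,1)M$, $\widetilde X=(1,-1)M$, $F=X_1X_2$ and $\widetilde F=X_1\widetilde X_2+X_2\widetilde X_1$. Neither $F$ nor $\widetilde F$ depends on the diagonal factor. The symmetry of $N$ gives, near $i$,
\[
F=1+F_2[N]k^{-2}+O(\cE),\qquad \widetilde F=\widetilde F_1k^{-1}+O(\cE),
\]
with $F_2[N]=O(\ell k_*)$ and a constant $\widetilde F_1=O(\ell)$.

The vectors $m^{(2)}M^{-1}$ and $\widehat m^{(2)}M^{-1}$ are symmetric. The first is constant, and the second is rational with at most simple poles at $\pm i$. Hence
\[
m^{(2)}=e_0X,\qquad \widehat m^{(2)}=(e_1+e_2\lambda)X+e_3w\widetilde X
\]
with constants $e_j$. By \eqref{rec1} and \eqref{rec2}, $e_0^2F(i)=1$ and $e_0e_3=-1$.

Now $m_1m_2=F/F(i)$ and $k^{-2}=-1+2\lambda^{-1}-2\lambda^{-2}+\cdots$. Cauchy's estimates and \eqref{rec1} give the formula for $b_n$, and also $a_n^2+a_{n-1}^2=\frac12-2F_2[N]+O(\cE)$. Divide the first identity in \eqref{rec2} by $m_1m_2$. It shows that $2(a_n^2-a_{n-1}^2)$ is the coefficient of $\lambda^{-1}$ in $-F(i)w\widetilde F/F$. Since $w/k=i(\lambda-1)$, that coefficient is $O(\cE)$.
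\end{proof}

\subsection{A small-norm problem with several scales}

By a \emph{parametrix} we mean a bounded, piecewise analytic matrix $P$ with $\det P=1$ and $P(\infty)=I$. Let $\Sigma$ be the union of the jump contours of $M$ and $P$. In all our cases it consists of a bounded number of segments, rays and circular arcs, and it stays away from $\pm i$. Put
\[
\Upsilon=P_-VP_+^{-1}-I\quad\text{on }\Sigma .
\]
Let $0<\ell\le k_*\le1$, and let $J\ge0$ be an integer with $2^Jk_*\lesssim1$. If $J>0$ we assume $\ell\asymp k_*$. For $0\le j\le J$ let $\Sigma_j$ be the part of $\Sigma$ where $2^{-j-1}<|k|/k_*\le2^{-j}$. The upper bound is dropped for $j=0$, and the lower bound for $j=J$.

\begin{proposition}\label{small}
Let $Q_0=I,Q_1,\dots,Q_J$ be constant matrices with $|Q_i^{-1}Q_j|\lesssim2^{|i-j|/2}$. Suppose that
\begin{equation}\label{hyp}
\sum_{j=0}^J\sup_{\Sigma_j}|Q_j^{-1}\Upsilon Q_j|\lesssim\eta,\qquad
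\int_{\Sigma_0}\Bigl(1+\frac{|k|}{k_*}\Bigr)^2|\Upsilon|\,|dk|\lesssim\eta\ell,\qquad
|PWP^{-1}|\lesssim\frac\epsilon{\langle k\rangle^{2}},
\end{equation}
with $\eta$ and $\epsilon$ small. Then RH problem \ref{hyb} has a solution $M=EP$, and near $\pm i$
\begin{equation}\label{E}
E=I+E_1/k+O(\eta\ell k_*+\epsilon),\qquad |E_1|\lesssim\eta\ell .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the Cauchy integral over $\Sigma$. We seek $E=I+\mathcal C(E_-\Upsilon)+f$, where
\[
E_-=I+v+f,\qquad v=\mathcal C_-(E_-\Upsilon),\qquad f(k)=\frac1\pi\iint\frac{(EPWP^{-1})(k')}{k-k'}\,dA(k').
\]
We use the norm $\|v\|=\max_j\|vQ_j\|_{L^2(\Sigma_j)}$. On $\Sigma_j$ put $\Upsilon_j=(1+|k|/k_*)Q_j^{-1}\Upsilon Q_j$. For $j\ge1$ the length of $\Sigma_j$ is $O(2^{-j}k_*)$, so \eqref{hyp} implies
\begin{equation}\label{sums}
\sum_j2^{j/2}\|\Upsilon_j\|_2\lesssim\eta\ell^{1/2},\qquad \sum_j2^j\|\Upsilon_j\|_1\lesssim\eta\ell .
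\end{equation}

The operator $\mathcal C_-:L^2(\Sigma_j)\to L^2(\Sigma_i)$ has norm $O(2^{-|i-j|/2})$. For $|i-j|\le1$ this is the uniform $L^2$ bound for the Cauchy operator on Ahlfors regular curves \cite{Da}. Otherwise it is the Hilbert--Schmidt bound. This decay cancels the growth of $Q_j^{-1}Q_i$. Hence $\|\mathcal C_-(v\Upsilon)\|\lesssim\eta\|v\|$. For bounded continuous $f$, the equation for $v$ therefore has a unique solution, and \eqref{sums} gives
\[
\|v\|\lesssim(1+\|f\|_\infty)\eta\ell^{1/2},\qquad \|E_-\Upsilon\|_2\lesssim(1+\|f\|_\infty)2^{J/2}\eta\ell^{1/2}\lesssim1+\|f\|_\infty .
\]
By Cauchy--Schwarz, $|E|\lesssim(1+\|f\|_\infty)(1+\dist(k,\Sigma)^{-1/2})$. The integral of $\dist(\cdot,\Sigma)^{-1/2}$ over any disc of radius $x$ is $O(x^{3/2})$. So the right side of the equation for $f$ is an affine map whose constant and linear parts are $O(\epsilon)$ in the supremum norm. It has a fixed point $f=O(\epsilon)$.

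Finally,
\[
\int_\Sigma\Bigl(1+\frac{|k|}{k_*}\Bigr)|E_-\Upsilon|\,|dk|\lesssim\sum_j\bigl(2^j\|\Upsilon_j\|_1+2^{j/2}\|v\|\,\|\Upsilon_j\|_2\bigr)\lesssim\eta\ell ,
\]
and \eqref{E} follows from $(k'-k)^{-1}=-k^{-1}+O(|k'|)$.
\end{proof}

We combine this with Lemma \ref{recon} as follows. Suppose that $P$ is symmetric near $\pm i$, and equal there, up to a diagonal right factor, to a symmetric matrix
\begin{equation}\label{Nexp}
N=I+N_1/k+N_2/k^2+O(\ell k_*^2),\qquad |N_j|\lesssim\ell k_*^{j-1},\qquad\det N=1 .
\end{equation}
Then $E$ is symmetric near $\pm i$, so in \eqref{E} we may replace $E_1$ by $\frac12(E_1-\sigma_1E_1\sigma_1)$. Adding this matrix to $N_1$ changes $F_2[N]$ by $O(\eta\ell^2)$. Therefore, for small $k_*$,
\begin{equation}\label{concl}
\text{\eqref{ab} holds with}\quad \cE=(\eta+k_*)\ell k_*+\epsilon .
\end{equation}

\subsection{The parametrix in region I}\label{regI}

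Here we use the double scaling of \cite{WXF}. With $\zeta=t^{1/3}k$ and $|k|\le c_0$,
\[
\theta=\tfrac43\zeta^3+s\zeta+O\bigl(t^{-2/3}(|s||\zeta|^3+|\zeta|^5)\bigr),\qquad r=R(-1)+O(t^{-1/3}|\zeta|).
\]
Let $P(k)=N(k)=M^P(\zeta;s)$ be the Painlev\'e II model of Appendix \ref{aP} with $r_0=R(-1)$. On the two segments in $\C^+$, both $\theta$ and $\frac43\zeta^3+s\zeta$ have imaginary part at least $c|\zeta|^3+cs_+|\zeta|-C$, by Proposition \ref{sign}. Hence $|\Upsilon|\lesssim t^{-1/3}e^{-c|\zeta|^3}$ on them. On the remaining contours $|\Upsilon|\lesssim e^{-ct\langle k\rangle^3}$.

So \eqref{hyp} and \eqref{Nexp} hold with $J=0$, $\eta=\ell=k_*=t^{-1/3}$ and $\epsilon=t^{-1}$. By \eqref{concl} and \eqref{FP},
\begin{equation}\label{resI}
2F_2[N]=t^{-2/3}\bigl(q'(s)+q(s)^2\bigr),\qquad \cE\asymp t^{-1}.
\end{equation}

\subsection{Local parametrices at the branch points}\label{airy}

In regions II and III we have $r=-1+O(\beta)$ for $|k|\le2\beta$. Put $\chi=0$ in region II and $\chi=\Omega+\omega$ in region III. On $\pm(\alpha,\beta)$,
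\begin{equation}\label{gapjump}
V=\mat0{e^{\pm i\chi}}{-e^{\mp i\chi}}0+O\bigl(\beta+\rho e^{2h}+e^{-2h}\bigr).
\end{equation}
Let $P^\infty$ be an outer parametrix whose jump is the first term, with at most fourth-root singularities at the branch points. Let $D_{\pm\beta}$ be the discs of radius $c(\beta-\alpha)$ around $\pm\beta$. In region III let $D_{\pm\alpha}$ be the discs of radius $c\min(\alpha,\beta-\alpha)$ around $\pm\alpha$. For $e=\alpha,\beta$ define $\zeta$ in $D_e$ by
\[
\varphi=\int_e^kg'=\tfrac23\zeta^{3/2},\qquad \zeta<0\ \text{on the gap}.
\]
For small $c$ this map is conformal and nearly linear, uniformly in $(n,t)$. On $\partial D_e$ we have $|\varphi|\asymp\Lambda_e$, where
\[
\Lambda_\beta=h_0,\qquad \Lambda_\alpha=\min(t\alpha^2\beta,\,h_0).
\]

In $D_\beta$, replace $r$, $S_1$ and $\rho$ by $-1$, $1$ and $0$. The matrices $V_0$ then become the jumps of the Airy model $\Psi$ of Appendix \ref{aA}. We put
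\[
P=P^\infty(de^{i\varphi})^{\sigma_3}\,\Psi_\infty(\zeta)^{-1}\Psi(\zeta)\,d^{-\sigma_3}.
\]

In $D_\alpha$, replace $r$, $S_1$ and $\rho$ by $-1$, $1$ and $T_0^2$, where $T_0=e^{-h_0}k/\alpha$. Put $\tilde d=d\,T_0^{\mp1}$ in $\C^\pm$. This function has no jump on $(0,\alpha)$. The jumps take the form $\tilde d_-^{\sigma_3}\widetilde V\tilde d_+^{-\sigma_3}$, where $\widetilde V$ equals
\[
\mat1101,\qquad\mat10{-1}1,\qquad\mat11{-1}{T_0^2}
\]
on the upper lens boundary, the lower lens boundary and the gap, respectively. We drop the entry $T_0^2$. Since $k\mapsto\zeta$ turns the picture by $\pi$, what remains are the jumps of $\Psi\sigma_3$. We put
\[
P=P^\infty(\tilde de^{i\varphi})^{\sigma_3}\,\sigma_3\Psi_\infty(\zeta)^{-1}\Psi(\zeta)\sigma_3\,\tilde d^{-\sigma_3}.
\]

In $D_{-\alpha}$ and $D_{-\beta}$ we define $P$ by symmetry. In both formulas the factor to the left of $\Psi$ has no jump and at most a square-root singularity, so it is analytic. Also $|de^{i\varphi}|\asymp1$ in $D_\beta$ and $|\tilde de^{i\varphi}|\asymp1$ in $D_\alpha$. By \eqref{Aasy},
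\begin{equation}\label{match}
P=P^\infty\bigl(I+O(\Lambda_e^{-1})\bigr)\quad\text{on }\partial D_e .
\end{equation}
If $Q$ is constant and $Q^{-1}P^\infty=O(1)$ on $\partial D_e$, the maximum principle for the analytic factor gives
\begin{equation}\label{inside}
Q^{-1}P=O(\Lambda_e^{1/3})\quad\text{in }D_e .
\end{equation}
The jump of $P$ differs from $V$ by $O(\beta+\rho e^{2h})$ in $D_\beta$, and by $O(\beta+e^{-2h})$ in $D_\alpha$. The terms containing $h$ occur on the gap only.

\subsection{The parametrix in region II}\label{regII}

Here $\alpha=0$ and $\beta\asymp(\tau/t)^{1/3}$. We assume that $\tau$ is large. In a disc $D_0=\{|k|<c\beta\}$ the function $h$ is analytic and even, and
\[
\zeta=\sqrt{2(h_0-h(k))},\qquad \zeta'(0)=\frac{\sqrt{\hat\tau}}\beta,\qquad \hat\tau=\frac{4t\beta^3}{\sqrt{1+\beta^2}},
\]
is an odd conformal map. The entry $\rho e^{2h}$ of $V$ may now be large. Up to the factor $\vartheta$ it equals $\varpi_0^2\zeta^2e^{-\zeta^2}$, where $\varpi_0=\sqrt\gamma\,e^{h_0}k/\zeta$. With the norms $\nu_p$ of Appendix \ref{aH}, put
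\[
X_p=\frac{2\nu_p\gamma\beta^2e^{2h_0}}{\pi(4\hat\tau)^{p+3/2}}\asymp t^{-2/3}e^{2\tau/3}\tau^{-p-5/6}.
\]
Let $p\ge0$ be the least integer with $X_p\le1$. Then $p\le L$ and $\beta^2e^{2h_0}\lesssim\tau^C$. Put $\varsigma=(-1)^p$ and
\[
\Delta=\Bigl(\frac{k-\beta}{k+\beta}\Bigr)^{1/4},\qquad Z=\frac{\sqrt{k^2-\beta^2}-i\beta}k,\qquad \Delta(\infty)=Z(\infty)=1 .
\]
On $(-\beta,\beta)$ we have $\Delta_+=i\Delta_-$ and $Z_+Z_-=-1$. So $\Delta^{\varsigma\sigma_2}Z^{-p\sigma_3}$ has the jump $\mathsf J$ required by \eqref{gapjump}.

In local formulas we continue $\Delta$ and $Z$ from $\C^+$ to all of $D_0$. Then $\Delta(0)=e^{i\pi/4}$, $\Delta'(0)/\Delta(0)=-1/(2\beta)$ and $Z=-ik/(2\beta)+O(k^3/\beta^3)$. The function $\varpi=\varpi_0(Z/\zeta)^p$ is analytic and has no zeros. By \eqref{Hasy}, on $\partial D_0$,
\begin{equation}\label{Hmatch}
\varpi^{-\sigma_3}Y_p(\zeta)\varpi_0^{\sigma_3}Z^{p\sigma_3}=\mat1{f_2}{f_1}1+O(\tau^{-1}),\qquad
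f_1=-\frac{\nu_p\varpi^2}{2\pi i\zeta},\quad f_2=-\frac{2\pi i}{\nu_{p-1}\varpi^2\zeta}.
\end{equation}
Here $|f_1|\asymp X_p$ and $|f_2|\asymp1/X_{p-1}$, with $f_2=0$ if $p=0$. The residues at $k=0$ are
\[
\operatorname{Res}f_1=2i\varsigma\beta X_p,\qquad \operatorname{Res}f_2=-2i\varsigma\beta/X_{p-1}.
\]

\emph{Case 1: $p=0$ or $X_p\ge\tau^{-1/2}$.} Then $f_2=O(\tau^{-1/2})$ on $\partial D_0$. Put
\[
U=\mat10{f_1}1,\qquad \cR=I+\frac{i\beta x}k\mat1{-\varsigma}\varsigma{-1},\qquad x=\frac{X_p}{1+X_p},\qquad N=\cR\Delta^{\varsigma\sigma_2}.
\]
We claim that $NU^{-1}$ is analytic at $0$. Let $v_1,v_2$ be the columns of $\Delta^{\varsigma\sigma_2}$. At $k=0$ we have $v_2'=\frac{i\varsigma}{2\beta}v_1$. The residue of $\cR$ annihilates $v_2(0)$ and maps $v_1(0)$ to $2i\varsigma\beta x\,v_2(0)$. So $\cR v_2$ is analytic, with value $(1-x)v_2(0)$ at $0$. The residue of $\cR(v_1-f_1v_2)$ is then $2i\varsigma\beta\bigl(x-X_p(1-x)\bigr)v_2(0)=0$, as claimed.

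Since $(1,1)\cR=(1,1)+(1+\varsigma)\frac{i\beta x}k(1,-1)$, multiplying out gives
\begin{equation}\label{FII}
F[N]=\frac{k^2-\mu^2}{k\sqrt{k^2-\beta^2}},\qquad
\mu^2=\begin{cases}4\beta^2x(1-x)=\beta^2\sech^2(\frac12\log X_p),&p\text{ even},\\0,&p\text{ odd}.\end{cases}
\end{equation}

\emph{Case 2: $p\ge1$ and $X_p<\tau^{-1/2}$.} Now $f_1=O(\tau^{-1/2})$, and we take $U=\sm1{f_2}01$. Conjugation by $\sigma_1$ preserves $F$. It reduces the construction of $N$ to Case 1, with $(\varsigma,X_p)$ replaced by $(-\varsigma,1/X_{p-1})$. So \eqref{FII} holds with $p-1$ in place of $p$.

In both cases $N$ is symmetric. We take $P^\infty=NZ^{-p\sigma_3}$, which is bounded outside the three discs. In $D_{\pm\beta}$ we use Section \ref{airy}. In $D_0\cap\C^+$ we put
\[
P=NU^{-1}\varpi^{-\sigma_3}Y_p(\zeta)\varpi_0^{\sigma_3},
\]
and in $D_0\cap\C^-$ the same expression times $\mathsf J^{-1}$. The jump of $P$ in $D_0$ is $\sm{\gamma k^2e^{2h}}1{-1}0$, and $P=O(\tau^C)$ there. Indeed, for $p\ge1$ the function $|\varpi_0|$ lies between two powers of $\tau$, and for $p=0$ only $\varpi_0^2$ occurs.

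By \eqref{Hmatch} and \eqref{match}, $\Upsilon=O(\tau^{-1/2})$ on the three circles. On $(-\beta,\beta)$ and inside the discs, $\Upsilon=O(\tau^C(\beta+e^{-c\tau}))$. On the lens segments outside the discs, Proposition \ref{sign} gives $\Upsilon=O(e^{-c\tau|k/\beta|^3})$. Elsewhere $\Upsilon=O(e^{-ct})$. So \eqref{hyp} and \eqref{Nexp} hold with $J=0$, $\ell=k_*=\beta$, $\eta=\tau^{-1/2}$ and $\epsilon=\tau^C/t$.

Apart from the one used in \eqref{FII}, each of $X_0,\dots,X_{2L}$ is either $\lesssim\tau^{-1/2}$ or $\gtrsim\tau^{1/2}$. Hence
\begin{equation}\label{resII}
2F_2[N]=\beta^2\Bigl(1-2\sum_{j=0}^L\sech^2\bigl(\tfrac12\log X_{2j}\bigr)\Bigr)+O(\cE),\qquad \cE\asymp\beta^2\tau^{-1/2}.
\end{equation}

\subsection{The parametrix in region III}\label{regIII}

\begin{rhp}\label{outer}
Find $N$, analytic off the gaps, whose jump is the first term of \eqref{gapjump}, with at most fourth-root singularities at $\pm\alpha,\pm\beta$ and with $N(\infty)=I$.
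\end{rhp}

\begin{proposition}\label{ell}
This problem has a unique solution. It is symmetric, $\det N=1$, and
\begin{equation}\label{FIII}
F[N]=\frac{k^2-\mu^2}{y(k)},\qquad \mu=\beta\dn\Bigl(\frac{K'}\pi\bigl(\chi-\tfrac\pi2\bigr),\kappa'\Bigr).
\end{equation}
For $k,k'$ outside the four discs the following bounds hold, uniformly in $\alpha,\beta,\chi$.
\begin{itemize}
\item If $\alpha\ge\beta/2$ or $|k|\ge\beta/2$, then $N(k)=O(1)$.
\item If $\alpha\le\beta/2$ and $|k|,|k'|\le2\beta$, then
\begin{equation}\label{two}
|N(k')^{-1}N(k)|^2\lesssim\frac{|k|+\alpha}{|k'|+\alpha}+\frac{|k'|+\alpha}{|k|+\alpha}.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Existence.} The map $k=\alpha\sn(u,\kappa)$ identifies the complement of the gaps with the strip $|\re u|<K$ modulo $2iK'$. It sends $iK'$ to $\infty$, and $dk/du=-y/\beta$. Fix a branch of $y^{1/2}$ on the strip. It is even in $u$ and changes sign under $u\mapsto u+2iK'$. For $0<v<K'$, its value at $\pm K+iv$ is $\mp i$ times its value at $\pm K-iv$.

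For a row vector $(f_1,f_2)$ put $\phi_j=y^{1/2}f_j$. The jump conditions become
\begin{equation}\label{glue}
\phi_1(u)=\pm ie^{\mp i\chi}\phi_2(\pm2K-u)\qquad\text{on }\re u=\pm K .
\end{equation}
So rows with these jumps correspond to meromorphic functions $\phi_1$ on $\C$ that have multiplier $-1$ under $2iK'$ and multiplier $-e^{-2i\chi}$ under $4K$. An entire function of this kind is bounded and antiperiodic, hence zero. The function
\begin{equation}\label{ker}
\cK(u)=\frac\pi{2K'}\sum_{j\in\Z}\frac{(-e^{-2i\chi})^j}{\sinh\bigl(\pi(u-4Kj)/(2K')\bigr)}
\end{equation}
has these multipliers. Modulo the lattice $\mathbb L=4K\Z+2iK'\Z$ it has one pole, at $0$, which is simple with residue one. Suitable multiples of $\cK(u-iK')$ and $\cK(u-2K-iK')$ give the two rows of $N$. Liouville's theorem gives $\det N=1$, uniqueness and symmetry.

\emph{Proof of \eqref{FIII}.} The function $yF[N]$ is entire, even and asymptotic to $k^2$, so it equals $k^2-\mu^2$. For the symmetric row $(1,1)N$ we have $\phi_2(u)=\phi_1(-u)$. Then \eqref{glue} gives $\phi_1(u+2K)=ie^{-i\chi}\phi_1(u)$. Hence $\phi_1$ is a multiple of
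\[
e^{i(\pi/2-\chi)u/(2K)}\,\mathrm H(u-u_0)/\mathrm H(u-iK'),
\]
where $\mathrm H$ is Jacobi's eta function. The multiplier under $2iK'$ forces $u_0=K+iK'+\frac{iK'}\pi(\chi-\frac\pi2)$ modulo $2K$. Now use $\mu=\pm\alpha\sn u_0$ and $\alpha\sn(K+iK'+iv,\kappa)=\beta\dn(v,\kappa')$.

\emph{The two-point formula.} Fix $k'$. Each row of $N(k')^{-1}N(k)/(k-k')$ has the same jumps as $N$, vanishes at infinity, and has a single simple pole. The corresponding $\phi_1$ is therefore a multiple of a translate of $\cK$. Comparing residues, we get
\begin{equation}\label{szego}
|N(k')^{-1}N(k)|\lesssim\frac{\beta|k-k'|}{|y(k)y(k')|^{1/2}}\max|\cK(u_*-u_*')|,
\end{equation}
where $u_*\in\{u,2K-u\}$ and $u'_*\in\{u',2K-u'\}$. For $k'=\infty$ the prefactor is $\beta|y(k)|^{-1/2}$.

\emph{The case $\alpha\le\beta/2$.} Here $K\asymp1$, while $K'$ may be large. The residue theorem gives the Fourier expansion
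\[
\cK(u)=-\frac{i\pi}{2K}\sum_{x\in\Z+\frac12-\frac\chi\pi}\frac{e^{i\pi xu/(2K)}}{1+e^{-\pi xK'/K}},\qquad 0<\im u<2K'.
\]
So $\cK=O(1)$ for $1\le\im u\le2K'-1$. The maximum principle for $\cK(u)\sin(\pi u/4K)$ on $|\im u|\le1$ then gives $|\cK(u)|\lesssim1+\dist(u,\mathbb L)^{-1}$ everywhere.

For $|k|\le2\beta$ outside the discs we have $|y|\asymp\beta(|k|+\alpha)$. Also $|dk/du|\lesssim|k|+\alpha$ whenever $|k|\lesssim\beta$. So if $\dist(u_*-u'_*,\mathbb L)$ is small, then $|k-k'|$ is at most $C(|k|+\alpha)$ times this distance. Thus \eqref{szego} implies \eqref{two}. With $k'=\infty$ it shows that $N=O(1)$ on $|k|=2\beta$, and hence on $|k|\ge2\beta$. By \eqref{two} this bound extends to $|k|\ge\beta/2$.

\emph{The case $\alpha\ge\beta/2$.} Here $K'\asymp1$ and $e^{-\pi K/K'}\asymp\kappa'^2\asymp(\beta-\alpha)/\beta$. On the four circles, $|y|\asymp\beta(\beta-\alpha)$ and $|\re u|\ge K-1$. By \eqref{szego} with $k'=\infty$, and by \eqref{ker},
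\[
|N|\lesssim\beta|y|^{-1/2}e^{-\pi K/(2K')}\lesssim1
\]
on these circles. The jumps are constant and unitary, so the Hilbert--Schmidt norm of $N$ is subharmonic across the gaps. The maximum principle completes the proof.
\end{proof}

We take $P^\infty=N$ and use Section \ref{airy} in the four discs. Put $k_*=\beta$, $\ell=\beta-\alpha$ and $\eta=1/\Lambda_\alpha$. By Lemma \ref{sizes}, $\eta$ is small when $L$ is large and $\delta$ is small.

If $\alpha\ge\beta/2$, let $J=0$. Otherwise choose $2^J\asymp\beta/\alpha$ and $Q_j=N(i2^{-j}\beta)$ for $j\ge1$. Then $2^J\lesssim h_0^{1/2}$, so $2^Jk_*\lesssim1$. Proposition \ref{ell} gives $|Q_i^{-1}Q_j|\lesssim2^{|i-j|/2}$, and $Q_j^{-1}N=O(1)$ on $\Sigma_j$ outside the discs. So on $\Sigma_j$ the matrix $Q_j^{-1}\Upsilon Q_j$ obeys the following bounds, which we state in the first quadrant.
\begin{itemize}
\item On $\partial D_e$ it is $O(\Lambda_e^{-1})$, by \eqref{match}. Each disc meets a bounded number of the $\Sigma_j$.
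\item In $D_\beta$ we have $\rho e^{2h}\lesssim(\beta/\alpha)^2e^{-ch_0}$, by \eqref{alpha}. In $D_\alpha$ we have $e^{-2h}\le e^{-ch_0}$. By \eqref{inside} and Lemma \ref{sizes}, the matrix is $O(\beta^c)$ inside the discs.
\item On the gap outside the discs, $h\gtrsim h_0$ and $h_0-h\gtrsim\Lambda_\alpha k^2/\alpha^2$. By \eqref{gapjump} the matrix is
\[
O\bigl(\beta^c+(k/\alpha)^2e^{-c\Lambda_\alpha k^2/\alpha^2}\bigr).
\]
\item On the lens segment leaving $e$, at distance $x$ from $e$ outside $D_e$, it is $O(\exp(-c\Lambda_e(x/x_e)^{3/2}))$. Here $x_e$ is the radius of $D_e$, and we used Propositions \ref{sign} and \ref{scalar}.
\item On the remaining contours it is $O(e^{-ct})$.
\end{itemize}
Since $(J+1)\beta^c\lesssim1/h_0$, these bounds give the first two conditions in \eqref{hyp}. By \eqref{W}, the third holds with $\epsilon=h_0^C/t$. This is smaller than $\eta\ell k_*\gtrsim(\beta/(th_0))^{1/2}\gtrsim t^{-2/3}h_0^{-1/2}$.

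Finally, $N$ is bounded on a contour of length $O(\ell)$ that surrounds the gaps and lies in $|k|\le2\beta$. Cauchy's formula on this contour gives \eqref{Nexp}. By \eqref{concl} and \eqref{FIII},
\begin{equation}\label{resIII}
2F_2[N]=\alpha^2+\beta^2-2\mu^2,\qquad \cE\asymp(\beta^2-\alpha^2)/\Lambda_\alpha .
\end{equation}

\subsection{Asymptotics across the front}

\begin{theorem}\label{main}
Let $(a,b)$ solve \eqref{toda}--\eqref{data}. There are $\delta>0$ and $L_0$ such that for every integer $L\ge L_0$, as $t\to\infty$,
\[
b_n(t)=\mathcal U+O(\cE),\qquad 2a_n(t)=1-\mathcal U+O(\cE),
\]
uniformly in each of the following regions.

\textup{(i)} In region I,
\[
\mathcal U=t^{-2/3}\bigl(q'(s)+q(s)^2\bigr),\qquad \cE=t^{-1},
\]
where $q''=sq+2q^3$ and $q(s)\sim R(-1)\Ai(s)$ as $s\to+\infty$. At a generic edge, $-q$ is the Hastings--McLeod solution.

\textup{(ii)} In region II, at a generic edge,
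\[
\mathcal U=\Bigl(1-\frac nt\Bigr)\Bigl(1-2\sum_{j=0}^L\sech^2x_j\Bigr),\qquad \cE=\Bigl(1-\frac nt\Bigr)\tau^{-1/2},
\]
where
\[
x_j=\frac\tau3+\frac12\log\frac{2\gamma\,j!\,\Gamma(j+\frac32)\,(1-n/t)}{\pi(4\tau)^{2j+3/2}} .
\]

\textup{(iii)} In region III, at a generic edge,
\[
\mathcal U=\alpha^2+\beta^2-2\beta^2\dn^2\Bigl(\frac{K'\Omega+K\log(\beta/\alpha)}\pi-K',\ \kappa'\Bigr),\qquad
\cE=\frac{\beta^2-\alpha^2}{\min\bigl(t\alpha^2\beta,\ \log(1/\beta)\bigr)},
\]
where $\alpha,\beta,\Omega$ are given by \eqref{beta}--\eqref{alpha}, and $\kappa',K,K'$ belong to the modulus $\kappa=\alpha/\beta$. Here $t\alpha^2\beta\gtrsim L$, and the constants do not depend on $L$.
\end{theorem}

\begin{proof}
In each region \eqref{ab} holds, by \eqref{concl}. Part (i) is \eqref{resI}.

In region II we have $\beta^2=(1-n/t)(1+O(\beta^2))$, $\hat\tau=\tau(1+O(\beta^2))$ and $h_0=\tau/3+O(\tau\beta^2)$. Hence $\frac12\log X_{2j}=x_j+O(\tau\beta^2)$, and \eqref{resII} gives (ii) for large $\tau$. For bounded $\tau$, part (ii) only says that $b_n$ and $2a_n-1$ are $O(t^{-2/3})$, which follows from (i).

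Part (iii) follows from \eqref{resIII}, \eqref{FIII}, \eqref{omega} and Lemma \ref{sizes}.
\end{proof}

\begin{remark}
No zone is left out. Take any sequence with $t\to\infty$, $n/t\to1$ and $s\to-\infty$. Along a subsequence, $(\tau-\log t)/\log\log t$ is either bounded above or tends to $+\infty$. In the first case \textup{(ii)} applies, and in the second \textup{(iii)} applies with $t\alpha^2\beta\to\infty$. In both cases the error is of smaller order than the amplitude of the wave. The $j$-th pulse sits at $\tau=\log t+(3j+\frac54)\log\log t+O(1)$, where $b_n$ dips from about $(\log t/4t)^{2/3}$ to about $-(\log t/4t)^{2/3}$.
\end{remark}

\section{Long-time Analysis of Perturbed Chains}\label{s5}

Consider the chain
\begin{equation}\label{fput}
\dot a_n=a_n(b_{n+1}-b_n),\qquad \dot b_n=2(a_n^2-a_{n-1}^2)+\varepsilon\bigl(f(a_n)-f(a_{n-1})\bigr),
\end{equation}
where $f\in C^1(0,\infty)$ and $f(a)=O(|a-\frac12|^{24})$ as $a\to\frac12$. These are the FPUT chains whose force agrees with the Toda force to this order at the equilibrium. Write $u_n=|a_n-\frac12|+|b_n|$. Norms of functions of $z$ are taken on $|z|=1$.

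\subsection{A uniform decay estimate}

\begin{proposition}\label{unif}
Let $H$ satisfy \eqref{data} and have no eigenvalues. Suppose that, for some number $t$,
\[
\|A\|_{C^4}+\|e^{-2tw}B\|_{C^4}+\|1/A\|_\infty\le C_0 .
\]
If $t$ is large in terms of $C_0$ and $L$, then the coefficients of $H$ obey the formulas of Theorem \ref{main}, and $\sup_nu_n\lesssim t^{-1/2}$. The constants depend on $H$ only through $C_0$.
\end{proposition}

\begin{proof}
RH problem \ref{basic} holds with $R=-e^{-2tw}B/A$. Sections \ref{s3} and \ref{s4} use it at a single time. They use the data only through $C^4$ bounds on $R$ and $1/\vartheta$, and through upper and lower bounds on $\gamma$. This proves the first claim. It also gives the decay for $|n/t-1|\le\delta$, because $\beta^2-\alpha^2\asymp(\beta\log(1/\beta)/t)^{1/2}$ in region III.

For $n\ge(1+\delta)t$ take $g=\theta$, $S=S_1=1$, $P=I$ and $\cO=\{0<\im\xi<c\}$. There $\im\theta\gtrsim t\im\xi$. Proposition \ref{small} and Lemma \ref{recon}, with $N=I$, give $u_n=O(t^{-1})$.

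For $0\le n\le(1-\delta)t$ we use the classical deformation \cite{DZ1,KT}. Take $g=\theta$, $\alpha=\beta=k_0$, $S_1=1$ and $\log S=\frac1{2\pi i}\int_{-k_0}^{k_0}\frac{\log\rho(x)}{x-k}dx$. Again $|S|\asymp|k|$ near $0$. Open thin lenses, on which $|\im\theta|\gtrsim t(\im\xi)^2$ with the correct signs. Then \eqref{W} holds. Let $P$ be the parabolic cylinder parametrices of \cite{DZ1,KT} in fixed discs around $\pm k_0$, and $I$ elsewhere. They are bounded and equal $I+O(t^{-1/2})$ on the circles. Their jumps differ from $V$ by $O(t^{-1/2}\log t\;e^{-ct|k\mp k_0|^2})$. These bounds involve only a lower bound for $\rho(k_0)$, the $C^1$ norm of $R$ and the $L^1$ norm of $\log\rho$ on $(-k_0,k_0)$, so they are uniform.

Proposition \ref{small}, with $J=0$, $k_*=1$, $\ell=1/\log t$ and $\eta=t^{-1/2}\log t$, now gives $M=I+O(t^{-1/2})$ near $i$. Apply Lemma \ref{recon} with $N=I$.

For $n<0$ use \eqref{refl}. Up to signs it replaces $A(z)$ and $B(z)$ by $A(-z)$ and $B(-1/z)$, so it preserves the hypothesis.
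\end{proof}

\subsection{Persistence of the front}

\begin{theorem}\label{pert}
Fix a solution of \eqref{toda}--\eqref{data} that has no eigenvalues and satisfies $A(\pm1)\neq0$. Let $(a,b)$ be the solution of \eqref{fput} that agrees with it at time $t_0$. Suppose either that $t_0=0$ and $|\varepsilon|$ is small enough, or that $\varepsilon=1$ and $t_0$ is large enough. Then $(a,b)$ exists for all $t\ge t_0$, and as $t\to\infty$,
\[
\sup_nu_n(t)\lesssim t^{-1/2},\qquad \|A(\cdot,t)-A_\infty\|_{C^4}\lesssim t^{-1},
\]
where $A_\infty$ has no zeros. All three parts of Theorem \ref{main} hold for $(a,b)$, with $R(-1)=-1$, $\rho=|w/A_\infty|^2$ and $\gamma=4/A_\infty(-1)^2$.
\end{theorem}

The hypothesis is open in the norm of \eqref{data}. It holds, for example, if $b=0$, $a_0<\frac12$ and $a_n=\frac12$ for $n\ne0$. The constants below are locally uniform in the Toda solution. So for every $f$ as above, the conclusion holds for a nonempty open set of solutions.

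\begin{proof}
Put $\widetilde B=e^{-2tw}B$. Let $(A_0,B_0)$ be the constant value of $(A,\widetilde B)$ along the Toda solution. The bootstrap assumption is
\begin{equation}\label{boot}
\|A-A_0\|_{C^4}+\|\widetilde B-B_0\|_{C^4}\le\tfrac12\min_{|z|=1}|A_0| .
\end{equation}
We start at a large time $t_1$. In the second case $t_1=t_0$. In the first case we fix $t_1$; by continuous dependence, the left side of \eqref{boot} at $t_1$ tends to zero with $\varepsilon$.

As long as \eqref{boot} holds, Rouch\'e's theorem excludes eigenvalues, and Proposition \ref{unif} gives $u_n\lesssim t^{-1/2}$. In particular the solution continues to exist, with the moment in \eqref{data} finite.

\emph{Step 1: localization.} Put $\mathcal F(a)=2a^2-\frac12+\varepsilon f(a)$ and
\[
e_n=2b_n^2+4\int_{1/2}^{a_n}\mathcal F(a)\,\frac{da}a\asymp u_n^2 .
\]
Then $\dot e_n=j_n-j_{n-1}$, where $j_n=4\mathcal F(a_n)b_{n+1}=O(e_n+e_{n+1})$. The function $\phi(x)=\log^{12}(1+e^x)$ satisfies $\phi'(x+x')\asymp\phi'(x)$ for $|x'|\le1$. Summation by parts shows that $\sum_n\phi(\pm n-C_1t)e_n$ does not increase if $C_1$ is large. The same is true of the Toda solution on $[0,t_1]$. So, with $n_0=\lceil C_1t\rceil$ and constants independent of $t_1$,
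\begin{equation}\label{loc}
\sum_n\bigl(1+(|n|-n_0)_+\bigr)^{12}u_n^2\lesssim1 .
\end{equation}
Here we also used that $\sum e_n$ is conserved.

\emph{Step 2: the Jost functions.} We claim that
\begin{equation}\label{poly}
\|\psi_\pm(\cdot,n)\|_{C^j}\lesssim(t+|n|)^{j+5/2},\qquad 0\le j\le4 .
\end{equation}
It suffices to treat $\psi_+$. By \eqref{loc}, Cauchy--Schwarz and Lemma \ref{jost}, $z^{-n}\psi_+(z,n)$ is bounded in $C^4$ for $n\ge n_0$. For $n<n_0$ the recurrence gives
\[
\psi_+(n)=p_1(\lambda)\psi_+(n_0)+p_2(\lambda)\psi_+(n_0+1)
\]
with real polynomials $p_1,p_2$ of degree at most $D=n_0-n$. The same identity holds for $\overline{\psi_+}$, and $\mathcal W(\overline{\psi_+},\psi_+)=w$. By Cramer's rule, $|wp_i|\lesssim|\psi_+(n)|$ on the circle.

The scattering relation gives $|T\psi_+|^2+|T\psi_-|^2=2\re(m_1m_2)$. By \eqref{rec1} the right side has mean value $2$. Since $|T|\asymp|w|$, we get $\|w^2p_i\|_{L^2}\lesssim1$. For trigonometric polynomials of degree $O(D)$, passing from $L^2$ to $L^\infty$ costs a factor $O(D^{1/2})$. By Bernstein's inequality, each division by $w$ and each derivative costs a factor $O(D)$. This proves \eqref{poly}.

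\emph{Step 3: the drift of the scattering data.} By Green's formula,
\[
\partial A/\partial b_n=\psi_-(n)\psi_+(n),\qquad \partial B/\partial b_n=\psi_-(n)\overline{\psi_+(n)} .
\]
By \eqref{evol}, the Toda part of \eqref{fput} leaves $(A,\widetilde B)$ fixed. Hence
\[
\partial_t(A,\widetilde B)=\varepsilon\sum_n\bigl(f(a_n)-f(a_{n-1})\bigr)\,\psi_-(n)\,\bigl(\psi_+(n),\ e^{-2tw}\overline{\psi_+(n)}\bigr).
\]
From \eqref{poly}, \eqref{loc} and $u_n^{22}\lesssim t^{-11}$ we obtain
\[
\|\partial_t(A,\widetilde B)\|_{C^4}\lesssim|\varepsilon|\sum_n(t+|n|)^9u_n^{24}\lesssim|\varepsilon|t^{-2}.
\]
The total drift is $O(|\varepsilon|/t_1)$, which is small in both cases. So \eqref{boot} holds for all $t\ge t_1$, and $A$ converges at the stated rate.

\emph{Step 4: the formulas.} Proposition \ref{unif} gives them in terms of $A(\cdot,t)$. Passing to $A_\infty$ does not affect (i), and changes $x_j$ in (ii) by $O(1/t)$. For (iii), define $\alpha$ by means of $A_\infty$. Then \eqref{alpha} holds at time $t$ up to a factor $1+O(1/t)$. This leaves an additional jump $I+O(1/t)$ on $(-\alpha,\alpha)$. Its contributions to the first two quantities in \eqref{hyp} are $O(h_0^C/t)$, which is smaller than $\eta\ell$. The rest of Section \ref{regIII} is unchanged.
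\end{proof}

\appendix
\section{Model RH Problems}

\subsection{The Painlev\'e II model}\label{aP}

Let $-1\le r_0\le1$ and $\Theta=\frac43\zeta^3+s\zeta$. The matrix $M^P(\zeta;s)$ is bounded and tends to $I$ at infinity. It has the jumps
\[
\mat10{r_0e^{2i\Theta}}1\ \text{on }\arg\zeta=\tfrac\pi6,\tfrac{5\pi}6,\qquad
\mat1{-r_0e^{-2i\Theta}}01\ \text{on }\arg\zeta=-\tfrac\pi6,-\tfrac{5\pi}6,
\]
with all rays oriented from left to right. The following facts are known \cite{HM,DZ2,FIKN}. The solution exists for all real $s$ and is unique, hence symmetric. Its bound and its expansion in powers of $1/\zeta$ are uniform for $s\ge-L$. The matrix $\Phi=M^Pe^{-i\Theta\sigma_3}$ satisfies $\Phi_s=(-i\zeta\sigma_3+q\sigma_1)\Phi$, where $q''=sq+2q^3$ and $q\sim r_0\Ai(s)$ as $s\to+\infty$.

It follows that both entries of $(1,1)\Phi$ solve $-\phi_{ss}+(q'+q^2)\phi=\zeta^2\phi$. Their product tends to $1$ as $s\to+\infty$. The third-order equation for such products gives
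\begin{equation}\label{FP}
F[M^P]=1+\frac{q'+q^2}{2\zeta^2}+O(\zeta^{-4}).
\end{equation}

\subsection{The Airy model}\label{aA}

Put $\phi_1=e^{-i\pi/6}\Ai(e^{i\pi/3}\zeta)$ and $\phi_2=e^{i\pi/6}\Ai(e^{-i\pi/3}\zeta)$, so that $\phi_1-\phi_2=-i\Ai(-\zeta)$. Take two curves from $0$ whose arguments stay close to $\pm\pi/6$. Between them let $\Psi=\sm{\phi_1}{\phi_2}{\phi_1'}{\phi_2'}$. Define $\Psi$ elsewhere by the jumps
\[
\mat10{-1}1\ \text{on the upper curve},\qquad \mat1101\ \text{on the lower curve},\qquad \mat01{-1}1\ \text{on }\R_-,
\]
with all contours oriented from left to right. The asymptotics of $\Ai$ give
\begin{equation}\label{Aasy}
\Psi e^{\frac23i\zeta^{3/2}\sigma_3}=\Psi_\infty\bigl(I+O(\zeta^{-3/2})\bigr),\qquad
\Psi_\infty=\frac{\zeta^{-\sigma_3/4}}{2\sqrt\pi}\mat11{-i}ie^{-i\pi\sigma_3/4}.
\end{equation}
The matrix $\Psi_\infty$ has the jump $\mathsf J$ on $\R_-$.

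\subsection{The orthogonal polynomial model}\label{aH}

The monic orthogonal polynomials for the weight $\zeta^2e^{-\zeta^2}$ on $\R$ are multiples of the Laguerre expressions $L_j^{(1/2)}(\zeta^2)$ and $\zeta L_j^{(3/2)}(\zeta^2)$. Their squared norms are
\[
\nu_{2j}=j!\,\Gamma(j+\tfrac32),\qquad \nu_{2j+1}=j!\,\Gamma(j+\tfrac52).
\]
Let $Y_p$ be the Fokas--Its--Kitaev matrix \cite{FIK} of degree $p$, conjugated by $\sigma_1$. It has the jump $\sm10{\zeta^2e^{-\zeta^2}}1$ on $\R$. Since the weight is even,
\begin{equation}\label{Hasy}
Y_p\,\zeta^{p\sigma_3}=\mat{1+O(\zeta^{-2})}{-\frac{2\pi i}{\nu_{p-1}\zeta}\,(1+O(\zeta^{-2}))}{-\frac{\nu_p}{2\pi i\zeta}\,(1+O(\zeta^{-2}))}{1+O(\zeta^{-2})},
\end{equation}
where $1/\nu_{-1}=0$.

\end{document}
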